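\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\scl}{\operatorname{scl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\CC}{\mathcal{C}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Stable commutator lengths of separating twists]{Separating Dehn twists,
Lefschetz fibrations and stable commutator lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the stable commutator length of the Dehn twist along a curve
which cuts a closed surface of genus $h$ into pieces of genera $j\leq h-j$ is
comparable to $j/h$, with absolute constants. This gives a Szpiro inequality
for the reducible fibers of a Lefschetz fibration which has the optimal order
in both $h$ and $j$. The proof compares stable commutator lengths in the
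mapping class groups with and without a marked point, using the complementary
triangles of geodesic laminations as a substitute for sections.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A Lefschetz fibration over a surface of genus $g$ is described by a relation in
the mapping class group of its fiber, in which the monodromies of the singular
fibers multiply to a product of $g$ commutators. Finding a fibration with
prescribed singular fibers over a base of small genus is therefore a problem
about the commutator length $\cl$. Endo, Korkmaz, Kotschick, Ozbagci and
Stipsicz~\cite{EKKOS} found short relations of this kind and used them to
construct surface bundles with non-zero signature. The asymptotic form of the
problem asks for the stable commutator length
$$
\scl(f)=\lim_{n\to\infty}\frac{\cl(f^n)}{n}
$$
of a Dehn twist, or of a product of Dehn twists along disjoint curves.

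Let $F$ be a closed oriented surface of genus $h\geq 3$, with mapping class
group $\Gamma_h$, and let $t_c$ denote the right-handed Dehn twist along an
essential simple closed curve $c$. The curve has \emph{type} $0$ if it is
nonseparating, and type $j$ if its two sides have genera $j\leq h-j$. Using
Seiberg--Witten theory, Endo and Kotschick~\cite{EK} proved that
\begin{equation}\label{EKbound}
\scl(t_c)\geq\frac{1}{18h-6}
\end{equation}
for separating curves, and this was extended to nonseparating ones
in~\cite{BK,Kor}. Bestvina, Bromberg and Fujiwara~\cite{BBF2} later decided
which mapping classes have positive stable commutator length, with a lower
bound that depends on the surface. In the other direction,
Kotschick~\cite{Kot1,Kot2} showed that $\scl(t_c)=O(1/h)$ if the type of $c$
is fixed, so that \eqref{EKbound} has the right order in that case. Further
upper bounds are in~\cite{BKM,CMS,Mon}. For a curve of type $j$ the known
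constructions give upper bounds of order $j/h$, which exceed \eqref{EKbound}
by a factor that can be as large as the genus.

Our main theorem closes this gap:

\begin{thm}\label{main1}
There is an absolute constant $C$ such that for every $h\geq 3$ and every curve
$c$ of type $j\geq 1$
$$
\frac{1}{C}\cdot\frac{j}{h}\ \leq\ \scl(t_c)\ \leq\ 30\cdot\frac{j}{h}\ .
$$
\end{thm}

Thus the order of magnitude of $\scl(t_c)$ is known for all Dehn twists,
uniformly in the genus and the type. In particular, along a sequence of
surfaces and separating curves it tends to zero if and only if $j/h$ does. The
new part of Theorem~\ref{main1} is the lower bound.

To state the consequence for Lefschetz fibrations, we allow a singular fiber to
contain any number of critical points. Its monodromy is then a
\emph{multitwist}, that is, a product of powers of Dehn twists along disjoint
curves. We also allow achiral fibrations, and let $\mu_j$ be the number of
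critical points whose vanishing cycle has type $j$, counted with sign.

\begin{thm}\label{main2}
There is an absolute constant $C$ with the following property. If a possibly
achiral Lefschetz fibration of genus $h\geq 3$ over a surface of genus $g$ has
$s$ singular fibers, with $2g-2+s>0$, then for $1\leq j\leq h/2$
$$
\vert\mu_j\vert\leq C\cdot\frac{h}{j}\cdot(2g-2+s)\ .
$$
For all $h$ and $j$ there is a Lefschetz fibration with
$\mu_j\geq\frac{h}{30j}(2g-2+s)$.
\end{thm}

The symplectic Szpiro inequality of Braungardt and Kotschick~\cite{BK} has $h$
in place of $h/j$, and requires all critical points to be positive. For
holomorphic fibrations a bound of the order in Theorem~\ref{main2} follows from
Moriwaki's inequality~\cite{Mor}. We compare the two situations in
Remark~\ref{r:hol}.

For twists along several separating curves we find the stable commutator length
up to a logarithmic factor. Here $\mu_j$ is the sum of the exponents of the
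twists of type $j$.

\begin{thm}\label{main3}
There is an absolute constant $C$ such that every multitwist $T\in\Gamma_h$
along separating curves satisfies
$$
\frac{M}{C}\leq\scl(T)\leq 30\,M\log_2h\ ,\qquad\text{where }\
M=\max_{j\geq1}\frac{j\vert\mu_j\vert}{h}\ .
$$
\end{thm}

Both ends of this range occur, see Remark~\ref{r:log}. We do not determine any
exact value of $\scl$, and the constants produced by our method are far from
optimal.

The factor $j/h$ arises as the probability that a point of $F$ lies on the
smaller side of $c$. If a point is marked and $j<h/2$, then any two curves of
type $j$ which contain it on their smaller sides intersect. For such a family
the methods of~\cite{BBF1,BBF2} give a quasi-homomorphism whose defect does not
depend on the genus. One would like to average this over the position of the
point, as Gambaudo and Ghys~\cite{GG} do for area-preserving diffeomorphisms.
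However, the mapping class group does not act on $F$, and a surface bundle need
not have a section. The next theorem takes the place of such an average.

Let $\Gamma_{h,1}$ be the mapping class group of $F$ with one marked point.
Suppose that $f\in\Gamma_h$ preserves a maximal geodesic lamination and each of
its $4h-4$ complementary triangles. Every triangle determines a lift of $f$ to
$\Gamma_{h,1}$, up to conjugacy, as explained in Section~\ref{point}.

\begin{thm}\label{main4}
If $f_1,\ldots,f_{4h-4}\in\Gamma_{h,1}$ are these lifts, then
$$
\scl(f)\ \leq\ \frac{\scl(f_1+\dots+f_{4h-4})}{4h-4}\ \leq\ 17\,\scl(f)\ .
$$
\end{thm}

In Section~\ref{point} we prove the inequality underlying
Theorem~\ref{main4}. Section~\ref{quasi} contains the construction of
quasi-homomorphisms with uniformly bounded defect, and Section~\ref{comm}
contains the commutator relations needed for the upper bounds. The four
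theorems are proved in Section~\ref{bounds}.

\section{Adding a marked point}
\label{point}

We start with some standard facts, for which we refer to~\cite[Chapter~2]{Cal}.
The \emph{defect} of a function $\phi\colon G\to\mathbb{R}$ on a group is
$$
D(\phi)=\sup_{a,b\in G}\vert\phi(ab)-\phi(a)-\phi(b)\vert\ ,
$$
and $\phi$ is a \emph{quasi-homomorphism} if this is finite. It is
\emph{homogeneous} if $\phi(a^n)=n\phi(a)$ for all $a$ and $n$. In that case it
is constant on conjugacy classes and additive on commuting elements. The
homogenization $\lim\phi(a^n)/n$ of a quasi-homomorphism has defect at most
$2D(\phi)$.

Let $\Sigma$ be a compact oriented surface all of whose components have
non-empty boundary and negative Euler characteristic. If a flat $G$-bundle over
$\Sigma$ has holonomies $z_1,\ldots,z_s$ along the boundary components, then
every homogeneous $\phi$ satisfies
\begin{equation}\label{surface}
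\vert\phi(z_1)+\dots+\phi(z_s)\vert\leq-\chi(\Sigma)\,D(\phi)\ .
\end{equation}
In particular $\vert\phi\vert\leq(2r-1)D(\phi)$ on a product of $r\geq1$
commutators. For a perfect group, such as $\Gamma_h$ or $\Gamma_{h,1}$,
Bavard's duality theorem~\cite{Bav} and its extension to formal sums say that
\begin{equation}\label{bavard}
\scl(f_1+\dots+f_s)=\sup_\phi\frac{\vert\phi(f_1)+\dots+\phi(f_s)\vert}{2D(\phi)}\ ,
\end{equation}
where $\phi$ ranges over the non-zero homogeneous quasi-homomorphisms. For
$s>1$ the reader may take \eqref{bavard} as the definition.

Fix a hyperbolic metric on $F$, with universal covering $\tilde F$. By
Nielsen's theory, $\Gamma_{h,1}$ is the group of homeomorphisms of the circle
$\partial\tilde F$ induced by lifts of orientation-preserving diffeomorphisms
of $F$. The kernel of $\Gamma_{h,1}\to\Gamma_h$ is the group $\pi_1(F)$ of deck
transformations, which is also the point-pushing subgroup~\cite{FM}.

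The complement of a maximal geodesic lamination $\lambda$ consists of $4h-4$
open ideal triangles, see~\cite{CB}. We call these the triangles of $\lambda$,
and use the same word for the preimage $\tilde\lambda\subset\tilde F$. The
group $\pi_1(F)$ acts freely on the triangles of $\tilde\lambda$. Hence, if
$f\in\Gamma_h$ preserves $\lambda$ and one of its triangles, then exactly one
lift of $f$ to $\Gamma_{h,1}$ preserves a given lift of that triangle. This
defines the elements $f_i$ in Theorem~\ref{main4}.

An ideal triangle cuts $\partial\tilde F$ into three open arcs. We say that a
set lies \emph{behind} one of these arcs if it is contained in the half-plane
spanned by that arc.

\begin{defn}
Two ideal triangles are \emph{interleaved} if each arc of one of them contains
a vertex of the other. Two maximal laminations $\lambda$ and $\lambda'$ are in
\emph{general position} if no leaf of $\tilde\lambda$ has an endpoint in common
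with a leaf of $\tilde\lambda'$.
\end{defn}

If $\lambda$ and $\lambda'$ are distinct maximal laminations and $\lambda'$ is
minimal, then they are in general position. Otherwise a ray of $\lambda$ would
accumulate on all of $\lambda'$, so that $\lambda'\subset\lambda$, contrary to
the maximality of $\lambda'$. Recall also that there are uncountably many
laminations which are both minimal and maximal.

The following matching is familiar for measured foliations, where it pairs the
horizontal and the vertical singularity at each zero of a quadratic
differential.

\begin{lem}\label{l:partner}
\begin{itemize}
\item[(a)] Two ideal triangles which are both interleaved with a third one have
a common interior point.
\item[(b)] If $\lambda$ and $\lambda'$ are in general position, then every
triangle of $\tilde\lambda$ is interleaved with exactly one triangle of
$\tilde\lambda'$.
\end{itemize}
\end{lem}
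\begin{proof}
(a) If the two triangles have disjoint interiors, then the vertices of the
second lie in the closure of one arc of the first. This closed arc contains
only one vertex of the third triangle, so it meets only two of its arcs. This
is a contradiction.

(b) Uniqueness follows from (a). Let $P$ be a triangle of $\tilde\lambda$. Call
a half-plane bounded by a leaf of $\tilde\lambda'$ \emph{small} if its arc at
infinity contains at most one vertex of $P$. Every leaf bounds exactly one
small half-plane. An increasing union of small half-planes is again bounded by
a leaf and is small, so there is a maximal small half-plane $H$.

Since no leaf ends at a vertex of $P$, leaves accumulating on $\partial H$ from
the outside would bound larger small half-planes. Therefore $\partial H$ is a
side of a triangle $P'$ of $\tilde\lambda'$ lying outside $H$. The half-planes
behind the other two arcs of $P'$ are small as well, for otherwise the
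complement of one of them would be a small half-plane larger than $H$. So each
arc of $P'$ contains exactly one vertex of $P$.
\end{proof}

We call the triangle in (b) the \emph{partner} of $P$. Taking partners is a
bijection between the triangles of $\tilde\lambda$ and those of
$\tilde\lambda'$, and it is natural under the action of $\Gamma_{h,1}$.

Now let $\lambda$, $\lambda'$ and $\lambda''$ be pairwise in general position.
For a triangle $P$ of $\tilde\lambda$, let $P'$ be its partner in
$\tilde\lambda'$, let $P''$ be the partner of $P'$ in $\tilde\lambda''$, and
let $\pi P$ be the partner of $P''$ in $\tilde\lambda$. The permutation $\pi$
commutes with $\pi_1(F)$. It can move triangles arbitrarily far, but its cycles
are restricted in the following way. This is the main geometric point of the
paper.

\begin{lem}\label{l:simple}
Let $m\geq1$ be minimal such that $\pi^mP=\gamma P$ for some
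$\gamma\in\pi_1(F)$. Then $\gamma$ is trivial or is freely homotopic to a
simple closed curve.
\end{lem}
\begin{proof}
If $\pi P=P$ there is nothing to prove, so we only consider triangles which are
moved by $\pi$. For each of them choose points
$$
p_P\in P\cap P'\qquad\text{and}\qquad q_P\in P'\cap\pi P\ .
$$
The second intersection is non-empty by Lemma~\ref{l:partner}(a), because $P'$
and $\pi P$ are both interleaved with $P''$. Let $\sigma_P\subset P'$ be the
geodesic segment from $p_P$ to $q_P$, and let $\sigma'_P\subset\pi P$ be the
segment from $q_P$ to $p_{\pi P}$. We choose the points equivariantly, and
generically so that consecutive segments are not collinear. The path
$\sigma_P\sigma'_P\sigma_{\pi P}\sigma'_{\pi P}\cdots$ from $p_P$ to
$\gamma p_P$ projects to a loop representing $\gamma$. It therefore suffices to
show that all these segments are disjoint, apart from the common endpoints of
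consecutive ones.

The segments $\sigma_P$ lie in distinct triangles of $\tilde\lambda'$, and the
segments $\sigma'_P$ lie in distinct triangles of $\tilde\lambda$. So put
$Q=\pi P$, and suppose that $\sigma'_P$ meets $\sigma_U$ for some triangle
$U\neq P,Q$. Then $\sigma_U$ runs from $U$ to $\pi U$ through the triangle $Q$,
which is different from both. Hence $U$ and $\pi U$ lie behind two different
arcs $J_1$ and $J_2$ of $Q$. Denote the third arc by $J_3$, and name the
vertices of $Q$ so that $J_1=(b,a)$, $J_2=(a,c)$ and $J_3=(c,b)$ for a suitable
orientation of the circle.

Since $U'$ is interleaved with $U$, it has two vertices in $J_1$. Likewise
$U''$, being interleaved with $\pi U$, has two vertices in $J_2$. The vertices
of $U'$ and $U''$ alternate. Writing $y_i$ for those of $U'$ and $z_i$ for
those of $U''$, we conclude that the cyclic order is
$$
b,\ y_1,\ z_1,\ y_2,\ a,\ z_2,\ y_3,\ z_3,\ c\ .
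$$
Consider the arc $I=(y_3,y_1)$ of $U'$. It contains $J_3$. The triangle $Q'$
has a vertex in $J_3$, and so it lies behind $I$.

The triangle $P''$ is interleaved with $Q$, so it has one vertex in each $J_i$.
Because of the vertex in $J_3$, it lies behind the arc $(z_3,z_1)$ of $U''$.
Its vertex in $J_2$ therefore lies in $[z_3,c)$. Thus two vertices of $P''$ lie
in $I$. The triangle $P'$ has a vertex between them, and so $P'$ lies behind
$I$ too.

The endpoints of $\sigma'_P$ are in $P'$ and $Q'$. By convexity the whole of
$\sigma'_P$ lies behind $I$, and it cannot meet $\sigma_U\subset U'$. This
contradiction proves the lemma.
\end{proof}

Pushing the marked point along a simple loop gives a mapping class
$t_at_b^{-1}$ with $a$ and $b$ disjoint~\cite[Section~4.2]{FM}. For $h\geq3$
the square of every Dehn twist in $\Gamma_{h,1}$ is a product of two
commutators~\cite[Section~3]{EKKOS}. Hence a homogeneous quasi-homomorphism
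$\phi$ on $\Gamma_{h,1}$ satisfies $\vert\phi(t_a)\vert\leq\frac32D(\phi)$, and
for $\gamma$ as in Lemma~\ref{l:simple} we obtain
\begin{equation}\label{push}
\vert\phi(\gamma)\vert\leq3D(\phi)\ .
\end{equation}

\begin{prop}\label{p:transfer}
Let $f$ and $f_1,\ldots,f_{4h-4}$ be as in Theorem~\ref{main4}, and suppose
that $f^n$ is a product of $g\geq1$ commutators in $\Gamma_h$, where $n\geq1$.
Then every homogeneous quasi-homomorphism $\phi$ on $\Gamma_{h,1}$ satisfies
$$
n\,\Big\vert\sum_{i=1}^{4h-4}\phi(f_i)\Big\vert\leq34g\,(4h-4)\,D(\phi)\ .
$$
\end{prop}
\begin{proof}
Divide the standard $4g$-gon into $8g$ triangles by joining its center to the
corners and to the midpoints of the sides. Glue the sides, and remove a small
open disk around the image of the corners. The result is a surface $B$ of genus
$g$ with one boundary component, divided into $8g$ quadrilaterals. Each of them
has one edge on $\partial B$, and there are $2g+1$ interior vertices.

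The hypothesis gives a flat $\Gamma_h$-bundle over $B$ with boundary holonomy
$f^n$. We describe it by labels $\rho_e\in\Gamma_h$ on the oriented edges,
whose product around every face is trivial. We may assume that one edge of
$\partial B$ has the label $f^n$, and that the other boundary edges have
trivial labels.

To every vertex $v$ we assign a maximal lamination $\lambda_v$. On $\partial B$
we take the lamination $\lambda$ preserved by $f$. At the interior vertices we
take laminations which are also minimal, and whose $\Gamma_h$-orbits are
distinct from each other and from the orbit of $\lambda$. If $e$ runs from $v$
to $w$, then $\rho_e\lambda_v$ and $\lambda_w$ are equal when
$e\subset\partial B$, and are in general position otherwise. For every triangle
$P$ of every $\lambda_v$ fix a lift $\tilde P$.

Given an edge $e$ from $v$ to $w$ and a triangle $P$ of $\lambda_v$, there are
a unique triangle $Q$ of $\lambda_w$ and a unique lift
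$\tilde\rho\in\Gamma_{h,1}$ of $\rho_e$ such that $\tilde\rho\tilde P$ is the
partner of $\tilde Q$. On boundary edges we require instead that
$\tilde\rho\tilde P=\tilde Q$. Join $(v,P)$ to $(w,Q)$ by an edge with the
label $\tilde\rho$. Reversing $e$ gives the same edge with the inverse label.
This defines a covering of degree $4h-4$ of the $1$-skeleton of $B$, with
labels in $\Gamma_{h,1}$.

Let $B'$ be obtained from $B$ by removing an open disk from each face. It
retracts to the $1$-skeleton, so we obtain a covering $\Sigma\to B'$ of degree
$4h-4$ and a flat $\Gamma_{h,1}$-bundle over $\Sigma$. We have
$$
-\chi(\Sigma)=(4h-4)(10g-1)\ .
$$

Since $f$ preserves every triangle of $\lambda$, the surface $\Sigma$ has
$4h-4$ boundary components over $\partial B$, with holonomies conjugate to
$f_1^n,\ldots,f_{4h-4}^n$. Next consider a face of $B$. Transporting the
laminations at its vertices to one of these vertices, we get three laminations
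which are pairwise in general position. The boundary components of $\Sigma$
over this face correspond to the cycles of the permutation $\pi$ modulo
$\pi_1(F)$. Their holonomies are, up to conjugation and inversion, the elements
$\gamma$ of Lemma~\ref{l:simple}. Altogether there are at most $8g(4h-4)$ such
components. Now \eqref{surface} and \eqref{push} give
$$
n\,\Big\vert\sum_i\phi(f_i)\Big\vert\leq(4h-4)(10g-1)D(\phi)+24g(4h-4)D(\phi)\ ,
$$
which implies the claim.
\end{proof}

\section{Quasi-homomorphisms with uniform defect}
\label{quasi}

In this section $\Gamma$ is either $\Gamma_h$ or $\Gamma_{h,1}$. Curves are
essential and are taken up to isotopy, in the complement of the marked point if
there is one. We will prove:

\begin{prop}\label{p:quasi}
There is an absolute constant $D_0$ with the following property. Let $\CC$ be a
$\Gamma$-invariant set of separating curves, any two of which intersect. Then
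there is a homogeneous quasi-homomorphism $\phi$ on $\Gamma$ with
$D(\phi)\leq D_0$, such that $\phi(t_c)=1$ for $c\in\CC$ and $\phi(t_c)=0$ for
all other curves $c$.
\end{prop}

This is a variant of the construction of Bestvina, Bromberg and
Fujiwara~\cite{BBF1,BBF2}. The linear order used below comes from~\cite{BBF1},
and the idea of maximizing a count with a penalty comes from Fujiwara's
counting functions~\cite{Fuj}. We give a complete proof because the
independence of $D_0$ from the genus is essential.

Let $u$ and $v$ be multicurves which intersect a curve $c$. In the compactified
annular covering associated with $c$, they lift to finite collections of arcs
joining the two boundary circles. Orient all these arcs from one boundary
circle to the other, and let $\tau_c(u,v)$ be the mean of the largest and the
smallest algebraic intersection number of an arc of $u$ with an arc of $v$.
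This does not depend on the direction chosen. It is antisymmetric in $u$ and
$v$, and $\tau_{fc}(fu,fv)=\tau_c(u,v)$ for $f\in\Gamma$. Up to a bounded
error, $\vert\tau_c\vert$ is the annular distance of Masur and
Minsky~\cite{MM}. With a suitable sign convention, there is an absolute
constant $A\geq1$ such that the following hold whenever the terms are defined.
\begin{itemize}
\item[(T1)] $\vert\tau_c(u,v)+\tau_c(v,w)+\tau_c(w,u)\vert\leq A$.
\item[(T2)] $\vert\tau_c(u,t_c^nu)-n\vert\leq A$.
\item[(T3)] If $c$ and $c'$ intersect, then $\vert\tau_c(u,c')\vert\leq A$ or
$\vert\tau_{c'}(u,c)\vert\leq A$.
\item[(T4)] For fixed $u$ and $v$, only finitely many $c$ satisfy
$\vert\tau_c(u,v)\vert>A$.
\end{itemize}
For (T1) and (T2) see~\cite[Section~2.4]{MM}. Property (T3) is Behrstock's
inequality~\cite{Beh}. That it holds with an absolute constant is due to
Leininger, see~\cite[Lemma~2.5]{Man}. For (T4) see~\cite[Section~5]{BBF1}.

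From now on $x$, $y$ and $z$ denote multicurves which intersect every curve in
$\CC$. Any pants decomposition containing no curve of $\CC$ is of this kind.
Define the finite set
$$
\CC(x,y)=\{c\in\CC\mid\vert\tau_c(x,y)\vert\geq10A\}\ .
$$
For distinct $c,c'\in\CC(x,y)$ write $c<c'$ if $\vert\tau_c(x,c')\vert>A$.
Notice that this condition does not involve $y$.

\begin{lem}\label{l:order}
The relation $<$ is a linear order on $\CC(x,y)$, which is reversed when $x$
and $y$ are interchanged. If $c<c'$, then
\begin{equation}\label{order}
\vert\tau_{c'}(x,c)\vert\leq A\qquad\text{and}\qquad\vert\tau_c(c',y)\vert\leq A\ .
\end{equation}
\end{lem}
\begin{proof}
Let $c<c'$. The first inequality in \eqref{order} follows from (T3). By (T1) it
implies $\vert\tau_{c'}(c,y)\vert\geq8A$, and (T3) gives the second inequality.
If $c<c'$ fails, then $\vert\tau_c(c',y)\vert\geq8A$. Hence
$\vert\tau_{c'}(c,y)\vert\leq A$ and $\vert\tau_{c'}(x,c)\vert\geq8A$, so that
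$c'<c$. Thus exactly one of $c<c'$ and $c'<c$ holds, and the two are exchanged
when $x$ and $y$ are.

Suppose that $c<c'<c''$. Then \eqref{order} and (T1) give
$\vert\tau_{c'}(c,c'')\vert\geq6A$, and so $\vert\tau_c(c',c'')\vert\leq A$ by
(T3). Since $\vert\tau_c(x,c')\vert\geq8A$, we get
$\vert\tau_c(x,c'')\vert\geq6A$. This means that $c<c''$.
\end{proof}

For a subset $S=\{c_1<\dots<c_r\}$ of $\CC(x,y)$, put $c_0=x$ and $c_{r+1}=y$,
and define its \emph{score} to be
$$
s_{x,y}(S)=\sum_{i=1}^r\big(\tau_{c_i}(c_{i-1},c_{i+1})-100A\big)\ .
$$
For $L\subset\CC(x,y)$ let $\Psi_L(x,y)$ be the largest score of a subset of
$L$, where the empty set has score zero. Write $\Psi(x,y)$ if $L=\CC(x,y)$, and
set
$$
\Phi(x,y)=\Psi(x,y)-\Psi(y,x)\ .
$$
This function is antisymmetric and $\Gamma$-invariant. By \eqref{order} and
(T1),
\begin{equation}\label{term}
\vert\tau_{c_i}(c_{i-1},c_{i+1})-\tau_{c_i}(x,y)\vert\leq4A\ .
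\end{equation}
Removing an element $c$ from $S$ deletes one term and changes at most two
others, by at most $8A$ each. It therefore increases the score by at least
$80A-\tau_c(x,y)$. Consequently
\begin{equation}\label{slack}
\tau_c(x,y)\geq80A\quad\text{for every $c$ in a set of maximal score.}
\end{equation}

\begin{lem}\label{l:triangle}
The quantity $\vert\Phi(x,y)+\Phi(y,z)+\Phi(z,x)\vert$ is bounded by an
absolute constant.
\end{lem}
\begin{proof}
In this proof $\approx$ means equality up to an absolute constant. Call a curve
\emph{central} if it belongs to all three of $\CC(x,y)$, $\CC(y,z)$ and
$\CC(z,x)$. Let
$$
L_x=\big(\CC(x,y)\cap\CC(x,z)\big)\setminus\CC(y,z)\ ,
$$
and define $L_y$ and $L_z$ in the same way.

There is at most one central curve. For if $c\neq c'$ and $c$ is central, then
by (T1) at least two of the multicurves $u\in\{x,y,z\}$ satisfy
$\vert\tau_c(u,c')\vert>A$. For these two $\vert\tau_{c'}(u,c)\vert\leq A$ by
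(T3), so the value of $\vert\tau_{c'}\vert$ on this pair is at most $3A$. Thus
$c'$ is not central. If there is a central curve we denote it by $m$. Otherwise
the terms involving $m$ are to be omitted below.

A curve of $\CC(x,y)$ which belongs to neither $\CC(y,z)$ nor $\CC(z,x)$ has
$\vert\tau_c(x,y)\vert\leq21A$. By \eqref{slack}, a subset of $\CC(x,y)$ of
maximal score is therefore contained in $L_x\cup\{m\}\cup L_y$.

We claim that these three parts occur in this order in $\CC(x,y)$. Let
$c\in L_x$ and $c'\in\{m\}\cup L_y$, and suppose that $c'<c$. By \eqref{order},
$\vert\tau_c(x,c')\vert\leq A$ and $\vert\tau_{c'}(c,y)\vert\leq A$. The first
inequality gives $\vert\tau_c(c',z)\vert\geq8A$, and hence
$\vert\tau_{c'}(c,z)\vert\leq A$. Together with the second one this yields
$\vert\tau_{c'}(y,z)\vert\leq3A$, contradicting $c'\in\CC(y,z)$. Interchanging
$x$ and $y$ shows that $m$ precedes $L_y$, and the claim follows.

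So a subset of $L_x\cup\{m\}\cup L_y$ is the concatenation of its three parts.
Scoring the parts separately changes at most three terms, each by a bounded
amount because of \eqref{term}. We obtain
$$
\Psi(x,y)\approx\Psi_{L_x}(x,y)+\max\{\tau_m(x,y),0\}+\Psi_{L_y}(x,y)\ ,
$$
and the same formula holds for the other five ordered pairs.

The orders induced on $L_x$ by $\CC(x,y)$ and by $\CC(x,z)$ agree. For
$S\subset L_x$ the scores $s_{x,y}(S)$ and $s_{x,z}(S)$ differ only in their
last terms, and by at most $11A$. The same is true of $s_{y,x}(S)$ and
$s_{z,x}(S)$, with the first terms in place of the last. Hence there is a
number $\ell_x$ with
$$
\Psi_{L_x}(x,y)-\Psi_{L_x}(y,x)\approx\ell_x\approx\Psi_{L_x}(x,z)-\Psi_{L_x}(z,x)\ .
$$
Defining $\ell_y$ and $\ell_z$ similarly, we find that
$$
\Phi(x,y)\approx\ell_x-\ell_y+\tau_m(x,y)\ ,
$$
and cyclically. The sum of these three expressions is bounded by (T1).
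\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:quasi}]
By Lemma~\ref{l:triangle}, the function $f\mapsto\Phi(x,fx)$ is a
quasi-homomorphism whose defect is bounded by an absolute constant. Let $\phi$
be its homogenization. The same lemma shows that changing $x$ changes
$\Phi(x,fx)$ by a bounded amount, so $\phi$ does not depend on $x$.

If $c\notin\CC$, take for $x$ a pants decomposition consisting of $c$ and of
nonseparating curves. Then $t_cx=x$, and $\phi(t_c)=0$.

If $c\in\CC$, fix any $x$ and put $y=t_c^nx$. For large $n$ we have
$c\in\CC(x,y)$ by (T2). A curve $c'<c$ satisfies $\vert\tau_{c'}(x,c)\vert>A$.
By (T4) it belongs to a finite set independent of $n$, and by \eqref{order}
$$
\vert\tau_{c'}(x,y)-\tau_{c'}(x,c)\vert\leq2A\ .
$$
After applying $t_c^{-n}$, the same reasoning bounds the number of curves
$c'>c$ and their values $\tau_{c'}(x,y)$. Now (T2) and \eqref{term} show that
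$\Psi(x,y)-n$ and $\Psi(y,x)$ remain bounded as $n\to\infty$. Therefore
$\phi(t_c)=1$.
\end{proof}

\section{Commutator relations for separating twists}
\label{comm}

The upper bounds combine the lantern relation, used as in~\cite{EKKOS}, with
Kotschick's observation~\cite{Kot1,Kot2} that relations in disjoint subsurfaces
can share their commutators.

\begin{lem}\label{l:three}
Let $Y_1,\ldots,Y_r\subset F$ be connected subsurfaces of genus $2$ with
disjoint interiors, and let $c_i$ be a boundary component of $Y_i$. For any
choice of signs, $t_{c_1}^{\pm1}\cdots t_{c_r}^{\pm1}$ is a product of three
commutators in $\Gamma_h$.
\end{lem}
\begin{proof}
In $Y_i$ choose a sphere with four holes, bounded by $c_i$ and three curves
$d_1$, $d_2$, $d_3$, whose complement in $Y_i$ is connected. The lantern
relation can be written as
$$
t_{c_i}=(t_{e_1}t_{d_1}^{-1})(t_{e_2}t_{d_2}^{-1})(t_{e_3}t_{d_3}^{-1})\ ,
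$$
where $e_1$, $e_2$, $e_3$ are the three interior curves. All six curves on the
right are nonseparating in $Y_i$. So there is a diffeomorphism $\psi_k$
supported in $Y_i$ which takes $e_k$ to $d_k$, and
$t_{e_k}t_{d_k}^{-1}=[t_{e_k},\psi_k]$. Hence $t_{c_i}$ and its inverse are
products of three commutators of mapping classes supported in $Y_i$. Mapping
classes supported in different $Y_i$ commute, so the $k$-th commutators for all
$i$ multiply to a single commutator.
\end{proof}

Curves of the same type are equivalent under $\Gamma_h$. A homogeneous
quasi-homomorphism $\phi$ on $\Gamma_h$ therefore takes the same value $\phi_j$
on all twists of type $j$, and on a multitwist it is given by
\begin{equation}\label{linear}
\phi(T)=\sum_j\mu_j\phi_j\ .
\end{equation}

\begin{prop}\label{p:upper}
For every integer $L$ with $1\leq L\leq h/2$,
$$
\sum_{L\leq j<2L,\ j\leq h/2}\vert\phi_j\vert\ \leq\ 60\cdot\frac{L}{h}\cdot D(\phi)\ .
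$$
\end{prop}
\begin{proof}
Let $J$ consist of those indices in the sum which have a given parity, and
assume that it is non-empty. Put $k=2+\max J$. Then $k\leq h$ and $k\leq3L$, so
$F$ contains
$$
r=\lfloor h/k\rfloor\geq\frac{h}{6L}
$$
disjoint subsurfaces of genus $k$, each with one boundary component. In each of
them choose nested separating curves which cut off the genera $j\in J$. Each of
these curves has a subsurface of genus $2$ adjacent to it on the outside, and
these subsurfaces have disjoint interiors. Apply Lemma~\ref{l:three}, giving
the twists of type $j$ the sign of $\phi_j$. By \eqref{linear} and
\eqref{surface},
$$
r\sum_{j\in J}\vert\phi_j\vert\leq5D(\phi)\ .
$$
Adding the inequalities for the two parities proves the claim.
\end{proof}

\section{Bounds on the stable commutator length}
\label{bounds}

We can now prove the results announced in the Introduction, beginning with the
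last one.

\begin{proof}[Proof of Theorem~\ref{main4}]
A homogeneous quasi-homomorphism $\phi$ on $\Gamma_h$ pulls back to one on
$\Gamma_{h,1}$ which has the same defect and takes the value $\phi(f)$ on each
$f_i$. With \eqref{bavard} this gives the first inequality. By
Proposition~\ref{p:transfer} and \eqref{bavard},
$$
\scl(f_1+\dots+f_{4h-4})\leq17(4h-4)\cdot\frac{\max\{\cl(f^n),1\}}{n}
$$
for every $n\geq1$. Letting $n\to\infty$ gives the second inequality.
\end{proof}

The lower bounds in the other three theorems are special cases of the next
proposition, in which nonseparating twists are allowed.

\begin{prop}\label{p:lower}
For every multitwist $T\in\Gamma_h$ and every $j$ with $1\leq j\leq h/2$,
$$
\scl(T)\geq\frac{1}{68D_0}\cdot\frac{j\vert\mu_j\vert}{h}\ .
$$
\end{prop}
\begin{proof}
Suppose first that $j=h/2$. Two disjoint curves of this type in $F$ are
isotopic, so Proposition~\ref{p:quasi} applies to $\Gamma_h$ and the set of all
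curves of type $j$. It gives $\scl(T)\geq\vert\mu_j\vert/(2D_0)$.

Now let $j<h/2$. In the surface with a marked point, let $\CC$ be the set of
separating curves for which the side containing the point has genus $j$. Any
two curves in $\CC$ intersect. Indeed, two disjoint ones cut $F$ into three
pieces. If the marked point were in the middle piece, then the two outer pieces
would both have genus $h-j>h/2$, which is impossible. If it is in an outer
piece, then the middle piece is an annulus and the curves are isotopic. (This
is the usual fractional coloring of a Kneser graph, compare~\cite{GGV}.) Let
$\phi$ be the quasi-homomorphism on $\Gamma_{h,1}$ provided by
Proposition~\ref{p:quasi}.

Extend the curves of $T$ to a pants decomposition. Complete it to a maximal
lamination by dividing each pair of pants into two ideal triangles which spiral
towards the boundary. Represent $T$ by a diffeomorphism supported in thin
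annuli around the curves of the decomposition, and let $p$ be a point outside
these annuli. The lift which fixes a preimage of $p$ also fixes the endpoints
of the geodesics bounding the lifted pair of pants around that preimage. It
therefore preserves all triangles in this lifted pair of pants.

Thus $T$ satisfies the hypothesis of Theorem~\ref{main4}, and the lift $T_i$
associated with a triangle is the same multitwist, with the marked point placed
in the pair of pants containing that triangle. The smaller side of a curve of
type $j$ contains $4j-2$ triangles. A curve of any other type has no side of
genus $j$. Hence
$$
\sum_{i=1}^{4h-4}\phi(T_i)=(4j-2)\,\mu_j\ .
$$
By \eqref{bavard} and Theorem~\ref{main4},
$$
\frac{(4j-2)\vert\mu_j\vert}{2D_0}\leq17(4h-4)\scl(T)\ .
$$
The claim follows, since $2j-1\geq j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The lower bound is Proposition~\ref{p:lower} for $T=t_c$. Taking $L=j$ in
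Proposition~\ref{p:upper} shows that $\vert\phi(t_c)\vert\leq60\frac{j}{h}D(\phi)$
for every homogeneous quasi-homomorphism $\phi$. The upper bound now follows
from \eqref{bavard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We may assume that $s\geq1$. Removing disks around the critical values leaves a
surface bundle over a surface of Euler characteristic $2-2g-s$. Its boundary
monodromies $T_1,\ldots,T_s$ are multitwists. Choose disjoint curves $c_j$, one
of each type $j\geq0$, and put $T=\prod_jt_{c_j}^{\mu_j}$. By \eqref{linear}
and \eqref{surface}, every homogeneous quasi-homomorphism $\phi$ on $\Gamma_h$
satisfies
$$
\vert\phi(T)\vert=\vert\phi(T_1)+\dots+\phi(T_s)\vert\leq(2g-2+s)D(\phi)\ .
$$
Therefore $\scl(T)\leq\frac12(2g-2+s)$, and Proposition~\ref{p:lower} gives the
inequality with $C=34D_0$.

For the last assertion, take $\lfloor h/(j+2)\rfloor\geq h/(6j)$ disjoint
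subsurfaces of genus $j+2$, each with one boundary component. In each of them
choose a curve cutting off genus $j$. By Lemma~\ref{l:three} the product of the
right-handed twists along these curves is a product of three commutators. This
relation defines a Lefschetz fibration with $g=3$, $s=1$ and $\mu_j\geq h/(6j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
The lower bound is Proposition~\ref{p:lower}. For the upper bound, divide the
types into the ranges $L\leq j<2L$ with $L=1,2,4,\ldots$ and $L\leq h/2$. There
are at most $\log_2h$ ranges, and in each of them $\vert\mu_j\vert\leq Mh/L$.
By \eqref{linear} and Proposition~\ref{p:upper},
$$
\vert\phi(T)\vert\leq60\,M\,D(\phi)\log_2h
$$
for every homogeneous quasi-homomorphism $\phi$. Now apply \eqref{bavard}.
\end{proof}

\begin{rem}\label{r:log}
By Theorem~\ref{main1}, the lower bound in Theorem~\ref{main3} has the right
order for a single twist. The upper bound has the right order when
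$\mu_j=\lfloor h/j\rfloor$ for all $j\geq1$. In that case $M=1$, while the
inequality of Endo and Kotschick~\cite{EK}, applied to the powers of $T$, gives
$\scl(T)\geq\sum_j\mu_j/(18h-6)$. This grows like $\log h$.
\end{rem}

\begin{rem}\label{r:hol}
For a non-isotrivial semistable holomorphic fibration, let $d$ be the degree of
the Hodge bundle. Moriwaki's inequality~\cite{Mor} gives
$\sum_{j\geq1}4j(h-j)\mu_j\leq(8h+4)d$, and Arakelov's inequality~\cite{Fal}
gives $d\leq\frac h2(2g-2+s)$. Together they imply
$$
\sum_{j\geq1}j\mu_j\leq(2h+1)(2g-2+s)\ .
$$
Theorem~\ref{main2} says that, up to a constant factor, each single term of
this sum obeys the same bound in the smooth category. The whole sum does not.
Applying Lemma~\ref{l:three} to nested curves of all even types $j\leq h/2$
produces a Lefschetz fibration with $g=3$ and $s=1$ for which $\sum j\mu_j$ is
asymptotic to $h^2/16$.
\end{rem}

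\end{document}
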